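# A family of left-orderable simple groups built from recursive braids

Claude

*Autonomous unpublished manuscript*

**Abstract.** To every subgroup $H$ of a braid group we attach a simple group $K(H)$ of homeomorphisms of the line which contains $H$. Its elements are described by diagrams whose strands carry recursive braids. We prove that $K(H)$ is of type $\mathrm F_m$, or $\mathrm{FP}_m$, exactly when $H$ is. This produces torsion-free simple groups of type $\mathrm F_m$ and not $\mathrm F_{m+1}$ for every $m$, and embeds every braid group in a torsion-free simple group of type $\mathrm F_\infty$.

*2020 Mathematics Subject Classification.* 20F65, 20E32, 20F36, 20F60.

*Key words.* Thompson groups, braid groups, simple groups, left-orderable groups, finiteness properties.

## 1. Introduction

This article sets out to separate torsion-free simple groups by their finiteness properties. A group is of type $\mathrm F_m$ if it has a classifying space with finite $m$-skeleton, so that $\mathrm F_1$ means finitely generated and $\mathrm F_2$ means finitely presented. It is of type $\mathrm{FP}_m(R)$ if the trivial module $R$ has a projective resolution which is finitely generated up to degree $m$. We omit $R$ when $R=\mathbb Z$.

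Skipper, Witzel and Zaremsky (2019) found simple groups of type $\mathrm F_m$ and not $\mathrm F_{m+1}$ for every $m$. A second family is due to Belk and Zaremsky (2022), and Llosa Isenrich, Schesler and Wu (2025) obtained simple groups of type $\mathrm{FP}_\infty$ with no finite presentation. All these groups permute the pieces of a Cantor set, and they contain every finite group.

Torsion-free simple groups with a finite presentation are much harder to come by. The first were the lattices of Burger and Mozes (2000), and the first left-orderable ones were constructed by Hyde and Lodha (2025). Both families are of type $\mathrm F_\infty$. There are also left-orderable simple groups which are finitely generated and not finitely presented (see Hyde & Lodha, 2019; Matte Bon & Triestino, 2020). To our knowledge, it has remained open for every $m\ge2$ whether a torsion-free simple group can be of type $\mathrm F_m$ and not $\mathrm F_{m+1}$.

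We approach this problem through the recursive braids of Aroca and Cumplido (2020). In their groups $BV_{n,r}(H)$, each strand of a diagram has a label in a subgroup $H$ of the braid group $\mathcal B_n$. When a strand is split, its label braids the new strands and reappears on each of them. They proved that finite generation passes from $H$ to $BV_{n,r}(H)$, and Skipper and Wu (2023) showed that $BV_{n,r}(H)$ is of type $\mathrm F_m$ if and only if $H$ is. These groups are not simple, because pure braids act trivially on the Cantor set.

We keep the labels and the recursion, but we change what a label does. A braid acts on a free group, and therefore on the circle at infinity of a punctured sphere. In suitable coordinates the free group is piecewise linear, and the braid is a homeomorphism which repeats itself at every scale. Strands then never cross, and every label is visible in an action on the line. Our main result is the following.

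**Theorem 1.** *For every $k\ge 2$ and every $H\le\mathcal B_k$ there is a group $K(H)$ of increasing homeomorphisms of $\mathbb R$ with these properties.*

1. *$K(H)$ is simple.*
2. *$H$ embeds in $K(H)$, and elements of $H$ which are conjugate in $K(H)$ are conjugate in $H$. If $H$ is finitely generated, the embedding is quasi-isometric.*
3. *Let $m\ge1$ and let $R$ be a non-zero commutative ring. Then $K(H)$ is of type $\mathrm F_m$ (resp. $\mathrm{FP}_m(R)$) if and only if $H$ is.*

Groups of increasing homeomorphisms of $\mathbb R$ are left-orderable, and in particular torsion-free. Suitable choices of $H$ therefore settle the problem above.

**Corollary 2.** *For every $m\ge1$ there is a left-orderable simple group of type $\mathrm F_m$ and not $\mathrm{FP}_{m+1}$. In particular, finitely presented left-orderable simple groups form infinitely many quasi-isometry classes. There is also a left-orderable simple group of type $\mathrm{FP}_\infty$ which is not finitely presented.*

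Belk, Fournier-Facio, Hyde and Zaremsky (2025) embedded the braid groups in finitely presented simple groups, and Scott (1984) built a finitely presented simple group with unsolvable conjugacy problem. In both cases the simple groups have torsion. We can remove it.

**Corollary 3.** *Every braid group and every right-angled Artin group embeds quasi-isometrically in a left-orderable simple group of type $\mathrm F_\infty$. There is a finitely presented left-orderable simple group with unsolvable conjugacy problem.*

Several ingredients come from earlier work. The action of braids at infinity goes back to Nielsen and Thurston (see Short & Wiest, 2000). Our coordinates are a variant of Thurston's description of Thompson's groups by piecewise projective maps (see Cannon et al., 1996, Section 7). From Hyde and Lodha (2025) we take the idea of commuting with a translation which is not itself locally allowed. The "only if" part of Theorem 1(3) follows the quasi-retract method of Alonso (1994) and Skipper et al. (2019). For the "if" part, we act on a complex whose vertices are labellings, and erase the labels from left to right.

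In Section 2 we define $K(H)$. In Section 3 we prove that it is simple and contains $H$. Section 4 deals with finiteness properties and with the subgroups $H$ that give the two corollaries.

## 2. The groups $K(H)$

In this section we let braids act on the line, and then use pieces of this action to define our groups. Throughout the article we fix $H\le\mathcal B_k$ and put
$$n=k+2,\qquad q=n^2,\qquad A=\mathbb Z[1/n].$$
Maps are composed from right to left, and $[f,g]=fgf^{-1}g^{-1}$.

### 2.1. Description of the action of braids on the line

Let $\Pi$ be an ideal polygon in the hyperbolic plane, with vertices $v_0,\dots,v_n$ in positive cyclic order. The reflections in its sides generate a group $W$. The translates of $\Pi$ under $W$ tile the plane, and the dual graph of the tiling is a tree.

Let $\mathbb F\le W$ be the orientation-preserving subgroup. Its quotient is the double of $\Pi$, a sphere with $n+1$ punctures. Let $x_i$ be the product of the reflections in the two sides at $v_i$, ordered so that $x_0x_1\cdots x_n=1$. These parabolic elements are the standard loops around the punctures, and $x_1,\dots,x_n$ is a free basis of $\mathbb F$.

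The vertices of the tiles are called *cusps*. They are dense in the circle at infinity $S^1$, on which $\mathbb F$ acts minimally. Each cusp lies in the $\mathbb F$-orbit of exactly one $v_i$, and we call $i\in\mathbb Z/(n+1)$ its *colour*. Colours are preserved by $W$.

By Artin (1947), $\mathcal B_n$ embeds in $\operatorname{Aut}(\mathbb F)$. The generator $\sigma_i$ sends $x_i$ to $x_ix_{i+1}x_i^{-1}$, sends $x_{i+1}$ to $x_i$, and fixes every other $x_j$, including $x_0$. These automorphisms are induced by orientation-preserving homeomorphisms of the punctured sphere, whose lifts extend to $S^1$. Hence $\mathcal B_n$ acts on $S^1$ by orientation-preserving homeomorphisms, characterized by
$$\beta\circ w=\beta(w)\circ\beta\qquad(\beta\in\mathcal B_n,\ w\in\mathbb F).\tag{1}$$

Let $t=\sigma_{n-1}$. It commutes with $\mathcal B_k=\langle\sigma_1,\dots,\sigma_{k-1}\rangle$, and we put $Q=\mathcal B_k\times\langle t\rangle\le\mathcal B_n$. Every braid maps cusps to cusps and permutes the colours. The group $\mathcal B_k$ fixes the colours $0$, $n-1$ and $n$, while $t$ fixes the first and exchanges the other two.

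We now pass to the universal cover of $S^1$. Let $\Lambda$ be the group of all lifts of elements of $\mathbb F$. It contains the positive generator $z$ of the deck group, and it is transitive on the lifted cusps of each colour. We lift every element of $Q$ so that it fixes the lifts of $v_0$. By (1), this gives an action of $\Lambda\rtimes Q$ on the line.

**Lemma 4.** *Two elements of $\Lambda\rtimes Q$ which agree on a non-empty open interval are equal.*

*Proof.* Suppose that $\gamma\beta$, with $\gamma\in\Lambda$ and $\beta\in Q$, is the identity on an open interval. It covers a homeomorphism $f=w_0\beta$ of $S^1$, with $w_0\in\mathbb F$, which is the identity on an open arc $U$.

If $w\in\mathbb F$ and $U\cap w^{-1}U\neq\emptyset$, then the elements $fwf^{-1}$ and $w$ of $\mathbb F$ agree on this open set. They are Möbius maps, so they are equal. Such elements $w$ generate $\mathbb F$, because the translates of $U$ cover the connected space $S^1$. Thus $f$ centralizes $\mathbb F$, and the automorphism $\beta$ is conjugation by $w_0^{-1}$.

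Every element of $Q$ fixes $x_0$ and $x_{n-1}x_n$. These two elements of a free group do not commute, so their centralizers meet trivially. Hence $w_0=1$ and $\beta=1$. Finally, $\gamma$ is a deck transformation with a fixed point, so $\gamma=1$. ∎

An interval $[i/n^j,(i+1)/n^j]$, with $i\in\mathbb Z$ and $j\ge0$, is called *standard of level $j$*. These intervals are the vertices of an infinite $n$-ary forest.

**Lemma 5.** *The universal cover of $S^1$ can be identified with $\mathbb R$ so that the following hold.*

1. *The set of lifted cusps is $A$, the colour of $a\in A$ is its class in $A/(n+1)A=\mathbb Z/(n+1)$, and $z(x)=x+n+1$.*
2. *Suppose that two standard intervals have levels of the same parity and left endpoints of the same colour. Then the increasing affine map between them is the restriction of an element of $\Lambda$.*
3. *Each $\gamma\in\Lambda$ is affine, with slope a power of $q$, on all standard intervals of sufficiently large level.*

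*Proof.* Let $T$ be a tile at distance $j$ from $\Pi$ in the dual tree. Each side of $T$ which does not separate $T$ from $\Pi$ cuts off a closed arc of $S^1$, on the side opposite to $T$. Call it an arc of level $j$. There are $n+1$ arcs of level $0$, and each arc of level $j$ is divided into $n$ arcs of level $j+1$.

Send the lifts of the arcs of level $j$, in order, to the standard intervals of level $j$, with a fixed lift of $v_0$ going to $0$. This defines an increasing bijection from the lifted cusps to $A$. Both sets are dense, so it extends to a homeomorphism.

A tile at distance $j$ is the image of $\Pi$ under a product of $j$ reflections. So the colour increases by $(-1)^j$ along an arc of level $j$. Since $n^{-j}\equiv(-1)^j$ modulo $(n+1)A$, item 1 follows.

In item 2, the tiles defining the two arcs differ by an element of $\mathbb F$. This element preserves colours and orientation, so it takes the first arc to the second. It also respects all their successive subdivisions. A suitable lift is therefore the required affine map.

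In item 3, let $w\in\mathbb F$ be covered by $\gamma$, and let $j$ exceed the distance from $\Pi$ to $w^{-1}\Pi$. The side defining an arc of level $j$ does not separate $\Pi$ from $w^{-1}\Pi$. Hence $w$ takes this arc to an arc of some level $j'$, and $j'\equiv j \pmod 2$ because $w$ preserves orientation. As before, $\gamma$ is affine on the corresponding intervals, with slope $n^{j-j'}$. ∎

We use these coordinates from now on. Let $A_0\subset A$ be the set of points of colour $0$, $n-1$ or $n$. It is dense and invariant under $\Lambda\rtimes Q$. Moreover, $\Lambda\rtimes H$ preserves the colour of each of its points.

### 2.2. Descriptions of $G_I(H)$ and $K(H)$

**Definition 6.** Let $h\in H$. A *recursive braid of type $h$* is the restriction of an element of the coset $\Lambda h$ to an interval $[a,b]$, where $a<b$ lie in $A$.

The type is well defined by Lemma 4. To explain the name, let $I$ and $I'=\gamma I$ be standard intervals as in Lemma 5(2). Then
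$$h|_{I'}=(h\gamma h^{-1})\circ h|_I\circ\gamma^{-1},$$
and the two outer factors lie in $\Lambda$. So, up to $\Lambda$, the map $h$ has at most $2(n+1)$ different restrictions to standard intervals. Splitting one of them into $n$ pieces gives $n$ members of the same finite list, all of type $h$. This replaces the splitting rule of Aroca and Cumplido (2020).

**Definition 7.** An *$H$-map* is an increasing homeomorphism $g\colon[a,b]\to[c,d]$ obtained by joining finitely many recursive braids with types in $H$, in such a way that the type changes only at points of $A_0$. Its *label* at $x\in[a,b)$ is the type $\lambda_g(x)$ of the piece immediately to the right of $x$. We say that $g$ is *unlabelled* if $\lambda_g$ is constantly $1$.

One can picture an $H$-map as a diagram with one labelled strand for each piece and no crossings. Inverses and compositions of $H$-maps are $H$-maps. Since $H$ normalizes $\Lambda$, labels multiply along strands:
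$$\lambda_{fg}(x)=\lambda_f(g(x))\,\lambda_g(x).\tag{2}$$
For a compact interval $I$ with distinct endpoints in $A_0$, we denote by $G_I=G_I(H)$ the group of $H$-maps from $I$ to itself.

Now put $\tau=zt$. Since $t$ fixes the multiples of $n+1$, the map $\tau$ takes each interval between consecutive multiples onto the next one. Hence $\mathcal C=\mathbb R/\langle\tau\rangle$ is a circle. Conjugation by $\tau$ preserves each coset $\Lambda h$, because $t$ commutes with $H$. It therefore takes $H$-maps to $H$-maps and preserves labels.

We call $I=[a,b]$ *short* if $a,b\in A_0$ and $a<b<\tau(a)$. In this case every $g\in G_I$ extends uniquely to a homeomorphism of $\mathbb R$ which commutes with $\tau$ and is the identity outside the intervals $\tau^jI$. We identify $G_I$ with the group of these extensions. Note that $G_{\tau I}=G_I$.

**Definition 8.** Let $G=G(H)$ be the group generated by the groups $G_I$, for all short intervals $I$. We define $K=K(H)=[G,G]$.

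Every $g\in G$ commutes with $\tau$ and restricts to an $H$-map on each compact interval with endpoints in $A$. Its label function $\lambda_g\colon\mathbb R\to H$ is $\tau$-periodic, so it takes finitely many values. If $I$ is short, then $gI$ is short and $gG_Ig^{-1}=G_{gI}$.

## 3. Labelled diagrams and simplicity

In this section we prove that $K$ is simple and that it contains $H$. We begin with the diagrams that have no labels.

### 3.1. Basics about unlabelled maps

The *residue* of $a\in A$ is its class in $A/(q-1)A=\mathbb Z/(q-1)$. Every residue class is dense. The residue determines the colour, since $n+1$ divides $q-1$.

The Higman–Thompson group $F_{q,r}$ consists of the increasing piecewise linear homeomorphisms of $[0,r]$ whose slopes are powers of $q$ and whose finitely many breakpoints lie in $\mathbb Z[1/q]=A$. It is of type $\mathrm F_\infty$ for every integer $r\ge1$ (Brown, 1987).

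**Lemma 9.** *Let $a<b$ and $c<d$ be points of $A$.*

1. *If $g\colon[a,b]\to[c,d]$ is unlabelled, then the residue of $g(x)-x$ is the same for all $x\in A\cap[a,b]$.*
2. *The unlabelled maps from $[a,b]$ to itself form a group of type $\mathrm F_\infty$.*
3. *If $a,c$ have the same residue, and so do $b,d$, then there is an unlabelled map $[a,b]\to[c,d]$.*

*Proof.* By Lemma 5(3), an unlabelled map is piecewise linear, with breakpoints in $A$ and slopes that are powers of $q$. Item 1 holds for all such piecewise linear maps, because $q\equiv1$ modulo $q-1$.

Conversely, let $g\colon[a,b]\to[c,d]$ be such a piecewise linear map, and suppose that $a$ and $c$ have the same residue. Then $g$ preserves residues, hence colours. For large $j$, it sends each standard interval of level $j$ in $[a,b]$ affinely onto a standard interval whose level has the same parity. By Lemma 5(2), $g$ is unlabelled.

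Thus the group in item 2 becomes some $F_{q,r}$ after translating by $-a$ and rescaling by a power of $q$.

For item 3, cut both intervals into pieces of length $q^{-j}$, with $j$ large. The two numbers of pieces are congruent modulo $q-1$. Cutting a piece into $q$ equal parts adds $q-1$ pieces, so we can make the two numbers equal. Now map the pieces affinely, in order. ∎

**Lemma 10.**

1. *Let $I$ be short. Let $a_1<\dots<a_l$ and $c_1<\dots<c_l$ be points of $A$ in the interior of $I$, such that $a_i$ and $c_i$ have the same residue for each $i$. Then some element of $[G_I,G_I]$ sends every $a_i$ to $c_i$.*
2. *For any short intervals $I$ and $J$, there are a short interval $I'$ and an element $g\in[G_{I'},G_{I'}]$ such that $gG_Ig^{-1}\le G_J$.*

*Proof.* For item 1, choose a short interval $I_0$ in the interior of $I$ which contains all the given points in its interior. Applying Lemma 9(3) between consecutive points gives $g_0\in G_{I_0}$ with $g_0(a_i)=c_i$. In the same way, since residue classes are dense, there is $f\in G_I$ with $fI_0\cap I_0=\emptyset$. The commutator $[g_0,f]$ agrees with $g_0$ on $I_0$.

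For item 2, write $I=[a,b]$ and choose $p\in(b,\tau(a))$. Then $I\subset(\tau^{-1}(p),p)$. After replacing $J$ by a short subinterval of one of its $\tau$-translates, we may assume that $J$ lies in this open interval too. So $I$ and $J$ lie in the interior of a short interval $I'$. By item 1, an element of $[G_{I'},G_{I'}]$ sends $a$ and $b$ into $J$. ∎

### 3.2. Simplicity

The next proof is the classical commutator argument of Higman (1954). The factor $t$ in $\tau=zt$ is there to make its first step work.

**Proposition 11.** *The group $K$ is simple. For every short interval $J$, the natural map $G_J\to G/K$ is surjective.*

*Proof.* First, $G$ acts faithfully on $\mathcal C$. Indeed, an element acting trivially is a power $\tau^j=z^jt^j$. It agrees with an element of $\Lambda\rtimes H$ on some interval, so $t^j\in H$ by Lemma 4. This forces $j=0$.

Let $M\le K$ be generated by the groups $[G_I,G_I]$, with $I$ short. It is normal in $G$. By Lemma 10(2), the image of every $G_I$ in $G/M$ lies in the image of $G_J$, which is abelian. Hence $G_J$ surjects onto $G/M$, and $M=K$. This group is non-trivial by Lemma 10(1).

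Let $N$ be a normal subgroup of $K$ containing an element $f\ne1$. By faithfulness, there is a short interval $O$ such that $O$ and $fO$ have disjoint images in $\mathcal C$. Then $G_O$ commutes with $fG_Of^{-1}$. For $g_1,g_2\in[G_O,G_O]$ we obtain
$$[g_1,g_2]=\big[[g_1,f],g_2\big]\in N.$$
So $N$ contains the second derived subgroup of $G_O$. By Lemma 10(2), it contains the second derived subgroup of $G_I$ for every short $I$.

Finally, let $I$ be short and let $g_1,g_2\in G_I$. Take a short interval $I'$ containing $I$ in its interior. By Lemma 10(1) there are $f_1,f_2\in G_{I'}$ such that $I$, $f_1I$ and $f_2I$ are pairwise disjoint. Then
$$[g_1,g_2]=\big[[g_1,f_1],[g_2,f_2]\big]\in N.$$
Therefore $N$ contains $M=K$. ∎

### 3.3. The copy of $H$

We now use the recursion to write each element of $H$ as a commutator in $G$.

**Proposition 12.** *There are an injective homomorphism $\iota\colon H\to K$ and a map $\rho\colon K\to H$ with the following properties.*

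1. *$\rho\circ\iota$ is the identity.*
2. *For all $g,s\in K$, the element $\rho(g)^{-1}\rho(gs)$ is one of the finitely many labels of $s$.*
3. *If $\iota(h)$ and $\iota(h')$ are conjugate in $K$, then $h$ and $h'$ are conjugate in $H$.*

*Proof.* The group $H$ fixes $x_0$ and $x_n$, so it fixes the points $0$ and $n$ of the line. The interval $[0,n]$ is short because $\tau(0)=n+1$.

Let $y\in\Lambda$ be the lift of $x_n$ or of $x_n^{-1}$ which fixes $-1$ and $n$ and moves the points between them to the right. For $h\in H$, the conjugate $hyh^{-1}$ lifts the same element of $\mathbb F$ and fixes $n$. Hence $y$ commutes with $H$. In particular $H$ fixes the point $e=y(0)\in(0,n)$, which has colour $0$.

Define $\iota(h)\in G_{[0,e]}$ to be the restriction of $h$ to $[0,e]$. This is a homomorphism to $G$. To see that it takes values in $K$, let $\widehat h\in G_{[0,n]}$ be the restriction of $h$ to $[0,n]$. It consists of infinitely many copies of $\iota(h)$, one on each interval $y^j[0,e]$ with $j\ge0$.

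Choose $a\in A_0$ with $a<0$ and $[a,n]$ short. By Lemma 9(1) applied to $y|_{[0,n]}$, the points $0$ and $e$ have the same residue. By Lemma 9(3), the map $y|_{[0,n]}$ therefore extends to an element $f\in G_{[a,n]}$. Since $y$ commutes with $h$, the conjugate $f\widehat hf^{-1}$ is the restriction of $h$ to $[e,n]$. Thus
$$\iota(h)=\widehat h\,\big(f\widehat hf^{-1}\big)^{-1}=[\widehat h,f]\in K.$$

Put $\rho(g)=\lambda_g(g^{-1}(0))$. Item 1 is immediate, and shows that $\iota$ is injective. Item 2 follows from (2), which gives
$$\rho(gs)=\rho(g)\,\lambda_s(s^{-1}g^{-1}(0)).$$

For item 3, suppose that $g\iota(h)g^{-1}=\iota(h')$. Since $\iota(h)$ fixes $0$, formula (2) shows that the label of $\iota(h')$ at $g(0)$ is $\lambda_g(0)\,h\,\lambda_g(0)^{-1}$. This label is $h'$ or $1$. In the first case we are done. In the second case $h=1$, and then $h'=1$ as well. ∎

## 4. Finiteness properties

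Fix $m\ge1$ and a non-zero commutative ring $R$. In this section $\mathcal P$ stands for one of the properties $\mathrm F_m$ and $\mathrm{FP}_m(R)$. In the first case we take $R=\mathbb Z$. The property $\mathcal P$ implies finite generation, and it passes to extensions and to subgroups of finite index. Our goal is the following statement.

**Theorem 13.** *The group $K(H)$ has $\mathcal P$ if and only if $H$ has $\mathcal P$.*

Call a directed system of complexes $(X_\alpha)$ *$\mathcal P$-trivial* if for every $\alpha$ there is $\beta\ge\alpha$ such that:

- the inclusion $X_\alpha\to X_\beta$ is zero on $\widetilde H_i(-;R)$ for $i<m$;
- if $\mathcal P=\mathrm F_m$ with $m\ge2$, every loop in $X_\alpha$ is null-homotopic in $X_\beta$.

We use Brown's criterion in the following form.

**Theorem 14** (Brown, 1987, Sections 1–3). *Let a group $\Gamma$ act cellularly on a CW complex $X$, and suppose that all cell stabilizers have $\mathcal P$.*

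1. *Suppose that $X$ is contractible and is the directed union of invariant subcomplexes $X_\alpha$, each with finitely many orbits of cells in every dimension. Then $\Gamma$ has $\mathcal P$ if and only if $(X_\alpha)$ is $\mathcal P$-trivial.*
2. *If $X$ is $(m-1)$-connected and has finitely many orbits of cells, then $\Gamma$ has $\mathcal P$.*

We identify simplicial sets with their geometric realizations. The simplicial set of all tuples of elements of a non-empty set is contractible.

For a group $\Gamma$ and a finite symmetric subset $S$ containing $1$, let $E_S(\Gamma)$ be the simplicial set of tuples $(g_0,\dots,g_p)$ with $g_i^{-1}g_j\in S$ for all $i,j$. The group $\Gamma$ acts freely on it. By Theorem 14(1), $\Gamma$ has $\mathcal P$ if and only if the system $(E_S(\Gamma))_S$ is $\mathcal P$-trivial.

### 4.1. Proof of Theorem 13

We first treat the groups $G_I$, and then assemble them around the circle $\mathcal C$. Related results for labelled versions of Thompson's group $F$, in which the labels do not move the interval, appear in Tanushevski (2016) and Witzel and Zaremsky (2018).

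Fix $I=[a,b]$ with $a,b\in A_0$. A *labelling* of $I$ is a right-continuous step function $u\colon[a,b)\to H$ with finitely many jumps, all at points of $A_0$. Labellings are multiplied pointwise. An $H$-map $g\colon I\to I'$ turns a labelling $u$ of $I$ into a labelling $g\cdot u$ of $I'$, given by
$$(g\cdot u)(g(x))=\lambda_g(x)\,u(x).$$
This is compatible with composition by (2), and it satisfies
$$(g\cdot u)^{-1}(g\cdot v)=(u^{-1}v)\circ g^{-1}.\tag{3}$$

**Definition 15.** Let $X$ be the simplicial set of all tuples of labellings of $I$. For a finite symmetric set $S\subset H$ containing $1$ and an integer $r\ge0$, let $X_{S,r}$ consist of the tuples $(u_0,\dots,u_p)$ such that every $u_i^{-1}u_j$ takes values in $S$ and has at most $r$ jumps.

The group $G_I$ acts on the contractible complex $X$, which is the directed union of the $X_{S,r}$. By (3), each $X_{S,r}$ is invariant.

**Lemma 16.** *The stabilizer in $G_I$ of every simplex of $X$ is of type $\mathrm F_\infty$. Each $X_{S,r}$ has finitely many orbits of simplices in every dimension.*

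*Proof.* We first show that for every labelling $u$ there is an $H$-map $\varphi\colon I\to I'$ with $\varphi\cdot u=1$. Choose points $a=a_0<\dots<a_l=b$ of $A_0$ such that $u$ has a constant value $h_i$ on $[a_i,a_{i+1})$. Put $\gamma_0=h_0^{-1}$.

Suppose that $\gamma_{i-1}\in\Lambda h_{i-1}^{-1}$ has been chosen. Since $a_i\in A_0$, the points $\gamma_{i-1}(a_i)$ and $h_i^{-1}(a_i)$ both have the colour of $a_i$. They thus lie in one $\Lambda$-orbit, and there is $\gamma_i\in\Lambda h_i^{-1}$ with $\gamma_i(a_i)=\gamma_{i-1}(a_i)$. Let $\varphi$ agree with $\gamma_i$ on $[a_i,a_{i+1}]$. Its label function is $u^{-1}$, as required.

Now take a simplex $(u_0,\dots,u_p)$ and choose $\varphi\colon I\to I'$ with $\varphi\cdot u_0=1$. By (3),
$$v_j:=\varphi\cdot u_j=(u_0^{-1}u_j)\circ\varphi^{-1}.$$
Let $c_0<\dots<c_s$ be the endpoints of $I'$ together with all the jumps of the $v_j$.

An element of $G_{I'}$ fixes $v_0=1$ if and only if it is unlabelled. An unlabelled element fixes all the $v_j$ if and only if it fixes each $c_i$. So the stabilizer of our simplex is isomorphic to the product of the groups of unlabelled self-maps of the intervals $[c_i,c_{i+1}]$. It is of type $\mathrm F_\infty$ by Lemma 9(2).

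Record the number $s$, the residues of the $c_i$, and the values of the $v_j$ on the intervals $[c_i,c_{i+1})$. For $p$-simplices of $X_{S,r}$ we have $s\le pr+1$, and all values lie in $S$. So there are finitely many possible records.

Suppose that a second simplex, with a map $\varphi'$ and points $c_i'$, has the same record. Lemma 9(3) gives an unlabelled map $\psi$ sending each $c_i$ to $c_i'$. Then $\varphi'^{-1}\psi\varphi\in G_I$ takes the first simplex to the second. ∎

**Proposition 17.** *If $H$ has $\mathcal P$, then $G_I$ has $\mathcal P$.*

The idea is to erase labels one subinterval at a time. A labelling may have many jumps, but this process never adds more than two jumps to the quotient of two labellings.

*Proof.* By Lemma 16 and Theorem 14(1), it suffices to prove that $(X_{S,r})$ is $\mathcal P$-trivial. Write $E_S=E_S(H)$. Given $S$, choose
$$S=S_0\subset S_1\subset\dots\subset S_m=S'$$
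such that each inclusion $E_{S_i}\to E_{S_{i+1}}$ is as in the definition of $\mathcal P$-triviality. Let $\epsilon\colon E_S\to E_{S'}$ be the inclusion, and let $\kappa\colon E_S\to E_{S'}$ be the constant map with value $1$.

*Claim.* For every simplicial set $Z$, the maps $\mathrm{id}\times\epsilon$ and $\mathrm{id}\times\kappa$ from $Z\times E_S$ to $Z\times E_{S'}$ agree on $H_i(-;R)$ for $i<m$. If $\mathcal P=\mathrm F_m$ with $m\ge2$, they also send each loop to freely homotopic loops.

The second assertion holds because a loop in $E_S$ can be contracted to the vertex $1$ inside $E_{S'}$. For the first, we construct maps $D_i\colon C_i(E_S;R)\to C_{i+1}(E_{S_{i+1}};R)$, for $0\le i<m$, such that
$$\partial D_i+D_{i-1}\partial=\epsilon-\kappa,\qquad D_{-1}=0.$$
For an $i$-simplex $\sigma$, the chain $\sigma-\kappa(\sigma)-D_{i-1}\partial\sigma$ is a reduced cycle in $E_{S_i}$. We let $D_i\sigma$ be a chain in $E_{S_{i+1}}$ which it bounds. Tensoring this partial chain homotopy with $C_*(Z;R)$ and applying the Eilenberg–Zilber theorem proves the claim.

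Let $Z\subset X_{S,r}$ be a finite subcomplex. Choose points $a=b_0<\dots<b_l=b$ of $A_0$ which include all the jumps of all the vertices of $Z$. For $0\le j\le l$, let $f_j(u)$ be the labelling equal to $1$ on $[a,b_j)$ and to $u$ on $[b_j,b)$. This defines simplicial maps $f_j\colon Z\to X_{S',r+2}$. The map $f_0$ is the inclusion, and $f_l$ is constant.

For $j<l$, define $\Phi_j\colon Z\times E_{S'}\to X_{S',r+2}$ on vertices by
$$\Phi_j(u,h)=\begin{cases}1&\text{on }[a,b_j),\\ h&\text{on }[b_j,b_{j+1}),\\ u&\text{on }[b_{j+1},b).\end{cases}$$
If $(u,h)$ and $(u',h')$ lie in a common simplex, then $\Phi_j(u,h)^{-1}\Phi_j(u',h')$ takes values in $S'$. Its jumps are among $b_j$, $b_{j+1}$ and the jumps of $u^{-1}u'$. So $\Phi_j$ is simplicial.

The assignment $\theta_j(u)=(u,u(b_j))$ is a simplicial map $Z\to Z\times E_S$. Every vertex of $Z$ is constant on $[b_j,b_{j+1})$, so
$$f_j=\Phi_j\circ(\mathrm{id}\times\epsilon)\circ\theta_j,\qquad f_{j+1}=\Phi_j\circ(\mathrm{id}\times\kappa)\circ\theta_j.$$
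By the claim, all the $f_j$ induce the same map on homology in degrees less than $m$. When $\mathcal P=\mathrm F_m$ and $m\ge2$, they also induce the same map on free homotopy classes of loops.

Every cycle and every loop of $X_{S,r}$ lies in some such $Z$, and $S'$ does not depend on $Z$. Hence the inclusion $X_{S,r}\to X_{S',r+2}$ has the required properties. ∎

The subgroup $K$ may have infinite index in $G$. To handle this we need a fact about kernels in direct products. Results of this kind are known from the theory of $\Sigma$-invariants (see Bieri & Geoghegan, 2010), and we include a short proof.

**Lemma 18.** *Let $\Gamma_1,\dots,\Gamma_l$ have $\mathcal P$, where $l\ge m+1$. Let $\chi_i\colon\Gamma_i\to\mathbb Z^d$ be homomorphisms with homomorphic sections $s_i$. Then the kernel $N$ of*
$$\chi_1+\dots+\chi_l\colon\Gamma_1\times\dots\times\Gamma_l\to\mathbb Z^d$$
*has $\mathcal P$.*

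*Proof.* The group $N$ acts on the join of the $l$ discrete sets $\Gamma_i/s_i(\mathbb Z^d)$, which is $(l-2)$-connected. Each coset in the $i$-th set contains an element of $\ker\chi_i$. So $N$ is transitive on the simplices of top dimension, and there are finitely many orbits of simplices.

Each stabilizer is conjugate to
$$\{(g_1,\dots,g_l)\in N \mid g_j\in s_j(\mathbb Z^d)\text{ for all }j\in J\}$$
for some non-empty set $J$ of indices. Forgetting one coordinate in $J$ identifies this group with $\mathbb Z^{d(|J|-1)}\times\prod_{i\notin J}\Gamma_i$, which has $\mathcal P$. Now apply Theorem 14(2). ∎

**Proposition 19.** *If $H$ has $\mathcal P$, then $K$ has $\mathcal P$.*

*Proof.* Consider the finite subsets of $A_0/\langle\tau\rangle\subset\mathcal C$ with at least $m+1$ elements, ordered by inclusion. Let $Y$ be the order complex of this poset, and let $Y_l$ be the subcomplex spanned by the subsets with at most $l$ elements. The group $K$ acts on $Y$ and preserves each $Y_l$.

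Fix a subset $\Sigma_0$ with $m+1$ elements. The relations $\Sigma\subset\Sigma\cup\Sigma_0\supset\Sigma_0$ show that $Y_l\to Y_{l+m+1}$ is null-homotopic. Hence $Y$ is contractible and $(Y_l)$ is $\mathcal P$-trivial.

Next we count orbits. By Lemma 10(1), applied in a small interval around $0$, any finite subset can be moved by $K$ so that it misses the image of $0$. It then lifts to a subset of $(0,\tau(0))$. Two such lifts lie in the interior of a common short interval. If they have the same sequence of residues, they are in the same $K$-orbit, again by Lemma 10(1). So there are finitely many orbits of subsets of each size, and $Y_l$ has finitely many orbits of simplices.

It remains to study the stabilizer of a simplex. Let $\Sigma$ be the largest subset in the corresponding chain, and let $\widetilde\Sigma$ be its preimage in $\mathbb R$. As an ordered set, $\widetilde\Sigma$ is a copy of $\mathbb Z$, and the stabilizer acts on it by translations. The kernel of this action is the group $K_\Sigma$ of elements of $K$ which fix $\widetilde\Sigma$ pointwise. The quotient is cyclic, so it suffices to show that $K_\Sigma$ has $\mathcal P$.

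Put $l=|\Sigma|\ge m+1$. Let $I_1,\dots,I_l$ be consecutive intervals between points of $\widetilde\Sigma$. They are short because $l\ge2$, and they cover one period. The pointwise stabilizer of $\widetilde\Sigma$ in $G$ is $G_{I_1}\times\dots\times G_{I_l}$. Hence $K_\Sigma$ is the kernel of
$$G_{I_1}\times\dots\times G_{I_l}\longrightarrow G/K.$$

Each factor has $\mathcal P$ by Proposition 17, and surjects onto $G/K$ by Proposition 11. In particular $G/K$ is a finitely generated abelian group. Let $\mathbb Z^d$ be its quotient by the torsion subgroup.

Each map $G_{I_i}\to\mathbb Z^d$ has a section. Indeed, take $d$ disjoint short subintervals of $I_i$. By Proposition 11, the $j$-th of them supports an element which maps to the $j$-th basis vector, and these $d$ elements commute. By Lemma 18, the kernel of the map from the product to $\mathbb Z^d$ has $\mathcal P$. It contains $K_\Sigma$ with finite index, so $K_\Sigma$ has $\mathcal P$.

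Theorem 14(1) now shows that $K$ has $\mathcal P$. ∎

**Proposition 20.** *If $K$ has $\mathcal P$, then $H$ has $\mathcal P$.*

*Proof.* Let $S\subset H$ be finite and symmetric, with $1\in S$. Choose $T\supset\iota(S)$ such that $E_{\iota(S)}(K)\to E_T(K)$ is as in the definition of $\mathcal P$-triviality. Let $S'\supset S$ be a finite symmetric subset of $H$ containing all the labels of all the elements of $T$. By Proposition 12, there are simplicial maps
$$E_S(H)\xrightarrow{\ \iota\ }E_{\iota(S)}(K)\longrightarrow E_T(K)\xrightarrow{\ \rho\ }E_{S'}(H)$$
whose composition is the inclusion. Hence $(E_S(H))_S$ is $\mathcal P$-trivial. ∎

Propositions 19 and 20 prove Theorem 13.

*Proof of Theorem 1.* Item 1 is Proposition 11, and item 3 is Theorem 13. The first part of item 2 is Proposition 12. If $H$ is finitely generated, then so is $K$. The homomorphism $\iota$ is then Lipschitz for the word metrics, and it has the Lipschitz left inverse $\rho$ by Proposition 12. So it is a quasi-isometric embedding. ∎

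### 4.2. Some specific subgroups $H$

We use the theorem of Kim and Koberda (2015) that every right-angled Artin group admits a quasi-isometric group embedding into a pure braid group.

*Proof of Corollary 2.* Take a direct product of $m+1$ free groups of rank $2$, and let $H_m$ be the kernel of the map to $\mathbb Z$ which sends every free generator to $1$. This group is of type $\mathrm F_m$ and not $\mathrm{FP}_{m+1}$ (Stallings, 1963; Bieri, 1976). Since $\sigma_1^2$ and $\sigma_2^2$ generate a free subgroup of rank $2$ in $\mathcal B_3$, we have $H_m\le\mathcal B_{3m+3}$. By Theorem 1, $K(H_m)$ is a left-orderable simple group of type $\mathrm F_m$ and not $\mathrm{FP}_{m+1}$. These groups are pairwise not quasi-isometric, because the properties $\mathrm F_m$ are quasi-isometry invariants (Alonso, 1994).

Now let $L$ be a finite acyclic flag complex which is not simply connected. In the right-angled Artin group defined by $L$, let $H_L$ be the kernel of the map to $\mathbb Z$ which sends every standard generator to $1$. Bestvina and Brady (1997) proved that $H_L$ is of type $\mathrm{FP}_\infty$ and is not finitely presented. It embeds in a braid group, and $K(H_L)$ has the same two properties. ∎

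*Proof of Corollary 3.* Braid groups are of type $\mathrm F_\infty$, so $K(\mathcal B_k)$ is of type $\mathrm F_\infty$. Theorem 1(2) and the theorem of Kim and Koberda give the first statement.

Bridson (2013) proved that some right-angled Artin group has a finitely presented subgroup $H$ with unsolvable conjugacy problem. Embed $H$ in a braid group. Then $K(H)$ is finitely presented. By Theorem 1(2), a solution to its conjugacy problem would give a solution for $H$. ∎

Mapping class groups of surfaces with boundary act on the line in the same way as braid groups, which suggests a natural continuation.

**Conjecture.** *The mapping class group of every compact orientable surface with non-empty boundary embeds in a left-orderable simple group of type $\mathrm F_\infty$.*

Our proof does not cover positive genus. It rests on Lemma 5, where we used that a punctured sphere is the double of a polygon.
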